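\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\bd}{\mathbf d}
\newcommand{\ez}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Positive critical points of the Sobolev quotient]{Positive critical points of the Sobolev quotient:\\ the problems of Bahri--Brezis and Bahri--Coron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on every closed Riemannian manifold of dimension $n\ge3$ and for every continuous $h$, the equation $-\Delta u+hu=u^{\frac{n+2}{n-2}}$ has a positive solution if and only if $-\Delta+h$ is coercive. The same holds for the critical $p$-Laplace equation, $1<p<n$, with the possible exception of scalar-flat metrics when $2<p<\frac{n+2}3$. We also extend the Bahri--Coron theorem to all $1<p<n$ and to all smooth bounded domains with nontrivial integral homology. In high dimension we find infinitely many positive solutions under a sign condition, with no symmetry assumption.
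\end{abstract}

\maketitle

\section{Introduction}

Much of the interest in refined forms of the Sobolev inequality comes from elliptic equations with critical growth, where compactness is lost through the concentration of extremal functions, see \cite{A2,BN,St,BL,BC}. Functions of almost minimal energy are now well understood for every exponent $p$. In this paper we study functions of high energy, and we use them to solve these equations in situations where minimization fails.

\subsection{The Sobolev quotient}
Let $n\geq 2$, $1<p<n$, and $q:=p^*=\frac{np}{n-p}$. We denote by $S$ the optimal constant in the inequality $\|Du\|_{L^p(\R^n)}\ge S\|u\|_{L^q(\R^n)}$. By \cite{A1,T} it is attained by the translates and dilates, called \emph{bubbles}, of
$$
U(|x|)=a_{n,p}\bigl(1+|x|^{\frac p{p-1}}\bigr)^{-\frac{n-p}p},\qquad \|U\|_{L^q(\R^n)}=1.
$$
Answering a question of Brezis and Lieb \cite{BL}, Bianchi and Egnell \cite{BE} for $p=2$, and Figalli and Zhang \cite{FZ} for all $p$, showed that the deficit in this inequality controls the distance from the bubbles to the sharp power $\max\{2,p\}$. See \cite{LZ,ACG,ZZ} for later developments.

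Throughout, $M$ is either a closed connected smooth Riemannian manifold of dimension $n$, with scalar curvature $R$, or the closure of a smooth bounded domain $\Omega\subset\R^n$. Accordingly $W$ stands for $W^{1,p}(M)$ or $W^{1,p}_0(\Omega)$. Given $h\in C(M)$, we set
$$
E(u):=\int_M|Du|^p+h|u|^p\,dx,\qquad N(u):=\biggl(\frac{E(u)}{S^p\|u\|_q^p}\biggr)^{\frac np},
$$
the second quantity being used when $E$ is \emph{coercive}, that is, when $E(u)\ge c\|u\|_W^p$. With this normalization, $k$ distant concentrated bubbles of equal mass have $N\approx k$. Up to multiples, the positive critical points of $N$ are the solutions of
\begin{equation}\label{eq}
-\Delta_pu+hu^{p-1}=u^{q-1},\qquad u\in W,\qquad u>0\ \text{ in the interior of }M.
\end{equation}

\subsection{The existence question: the problems of Bahri--Coron and Bahri--Brezis}
Coercivity is necessary for \eqref{eq} to be solvable. If in addition $\inf N<1$, then the infimum is attained. This is how the Yamabe problem \cite{A2,Sch} and the Brezis--Nirenberg problem \cite{BN} were solved; for $p\ne2$ see \cite{GV,D1}. In many cases, however, there is no minimizer: for instance in a domain with $h\ge0$, or on a closed manifold when $p=2$ and $h$ is large.

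For $p=2$ and $h=0$, Bahri and Coron \cite{BC} proved that \eqref{eq} has a solution whenever $H_d(\Omega;\Z/2)\ne0$ for some $d\ge1$. Whether it is enough that $\Omega$ be non-contractible is a well-known question, see \cite{B}. For $p\neq2$, the results of this kind known to us require a small hole or some symmetry \cite{MP,MSS}.

A closed manifold always has nontrivial homology, and Bahri and Brezis \cite{BB} asked whether, for $p=2$, coercivity alone implies existence. They proved this for $n\le5$, and in higher dimension under additional topological assumptions on $M$.

Our first theorem answers their question for all continuous potentials and in every dimension.

\begin{thm}\label{thm:closed}
Let $M$ be closed, $1<p<n$, and $h\in C(M)$. If $2<p<\frac{n+2}3$, assume that $R\not\equiv0$. Then \eqref{eq} has a solution if and only if $E$ is coercive.
\end{thm}

The second one contains the Bahri--Coron theorem for the $p$-Laplacian.

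\begin{thm}\label{thm:domain}
Let $1<p<n$, let $h$ be constant, and assume that $H_d(\Omega;\Z)\ne0$ for some $d\ge1$. Then \eqref{eq} has a solution if and only if $E$ is coercive. In particular, $-\Delta_pu=u^{p^*-1}$ has a positive solution in $W^{1,p}_0(\Omega)$.
\end{thm}

Since odd torsion is allowed, this goes beyond \cite{BC} also for $p=2$. By the theorems of Hurewicz and Whitehead, it covers every simply connected domain which is not contractible.

In high dimension the proof gives much more than one solution. Set $c_n:=\frac{n-2}{4(n-1)}$.

\begin{thm}\label{thm:many}
Let $h\in C(M)$ be such that $E$ is coercive, and assume one of the following:
\begin{enumerate}
\item[(i)] $M$ is closed, $1<p<2$, and $n>p^2$;
\item[(ii)] $M$ is closed, $p=2$, $n\ge5$, and $h>c_nR$ at some point;
\item[(iii)] $M$ is closed, $2<p<\frac{n+2}3$, and $R<0$ at some point;
\item[(iv)] $M=\overline\Omega$, $H_d(\Omega;\Z)\ne0$ for some $d\ge1$, $n>p^2$, and $h>0$ on $\overline\Omega$.
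\end{enumerate}
Then \eqref{eq} has infinitely many solutions. In case {\rm(ii)} they are not bounded in $L^\infty(M)$.
\end{thm}

\begin{rem}
The threshold in (ii) is sharp: for smooth $h<c_nR$ the set of solutions is compact \cite{D3}. On the round sphere with constant $h>c_nR$, unbounded families were constructed by Chen, Wei, and Yan \cite{CWY} using symmetry. Some assumption on $\Omega$ is needed in Theorem~\ref{thm:domain} and in (iv), since there is no solution when $\Omega$ is star-shaped and $h\geq0$ is constant \cite{GV}.

We do not settle the scalar-flat case excluded in Theorem~\ref{thm:closed}, the case of potentials that are only bounded, or the case of non-contractible domains with the integral homology of a point.
\end{rem}

\subsection{Strategy of the proof}
As in \cite{BC,BB}, we map the probability measures with at most $k$ atoms into the sublevel sets of $N$, placing a bubble at each atom. We then show that, in the absence of solutions, a suitable homology class is both zero and nonzero in $(\{N<k+1\},\{N<k\})$.

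In \cite{BC,BB} the bubbles are added and the energy of their sum is expanded. For $p\ne2$, it is explained in \cite{FZ} that Taylor expansions are inadequate already near a single bubble, and pointwise inequalities take their place. We follow the same principle, although the stability theorem itself is not needed. We add the \emph{densities} of the bubbles, that is, we take $u^q=\sum\alpha_iU_i^q$. A pointwise inequality then shows that the energy is subadditive, with a definite gain wherever two bubbles overlap.

Set $\beta:=\frac{n-p}{p-1}$. Two bubbles of size $1/\lambda$ at distance $r$ gain $(\lambda r)^{-\beta}$, while the metric and the potential cost $\lambda^{-\gamma}$ per bubble, for some $\gamma$. If the atoms lie in a set of dimension $e$, then $r\sim k^{-1/e}$. The gain has to beat the cost while $k\lambda^{-\gamma}$ stays below $1$, and this requires
$$
\frac1\gamma<\frac1\beta+\frac1e.
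$$
For $p=\gamma=2$ and $e=n$, this is the restriction $n\le5$. For $e=1$ there is no restriction.

Our main point is that one can always take $e=1$, even on a sphere. We slice a cycle of $M$ into curves, and we consider the measures whose $k$ atoms lie on one and the same slice. These form a cycle, which is homologically nontrivial when $k$ is a prime power. The reason is the divisibility of the binomial coefficients $\binom kj$, used as in the work of Fuks and Vassiliev on braid groups \cite{Fu,Va}. Related ideas appear in waist and equipartition theorems \cite{Gr,BZ}, and in the min-max problems of \cite{Gu}.

The induction on $k$ used in \cite{BC} does not apply to this cycle. We detect it instead by proving that $N\ge k$ on all functions which split their mass equally near $k$ distinct points of a suitable region. This follows from a local Sobolev inequality with a remainder term, and it is here that the assumptions of Theorem~\ref{thm:many} enter.

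\subsection{Structure of the paper}
Section~\ref{sec:upper} contains the upper bounds for the energy, and Section~\ref{sec:lower} the lower bound. In Section~\ref{sec:top} we study the cycles of atomic measures. The theorems are proved in Section~\ref{sec:proof}, and the local Sobolev inequalities in the appendix.

\medskip
\noindent{\bf Notation.}
Positive constants $c,C$ may change from line to line, and $\|\cdot\|_s$ is the norm of $L^s(M)$. We set
$$
\Sigma:=\{u\in W:\ u\ge0,\ \|u\|_q=1\},\qquad \Sigma^t:=\{u\in\Sigma:\ N(u)<t\},\qquad\rho_u:=u^q\,dx.
$$
The compact space $\cP$ of probability measures on $M$ carries the $1$-Wasserstein distance $\bd$. We write $\cB_k(Y)$ for the probability measures $\mu=\sum\alpha_i\delta_{x_i}$ with at most $k$ atoms, all in $Y$, and $\cC_k(Y):=\cB_k(Y)\setminus\cB_{k-1}(Y)$, with $\cB_0=\emptyset$. For $\mu\in\cC_k(Y)$ we put $\bar\mu:=\frac1k\sum\delta_{x_i}$. Finally
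$$
\cS_k:=\Bigl\{\tfrac1k\textstyle\sum_{i=1}^k\delta_{x_i}:\ x_i\in M\Bigr\}\subset\cB_k(M),
$$
where repetitions are allowed. This is the $k$-th symmetric product of $M$, a compact polyhedron.

\section{Superposition of bubbles}\label{sec:upper}

Let $\Lambda:=\min E(u)/\|u\|_p^p$ and let $\phi\ge0$ be a minimizer, so that $-\Delta_p\phi+h\phi^{p-1}=\Lambda\phi^{p-1}$. As $h$ is bounded, $E$ is coercive if and only if $\Lambda>0$, which we assume from now on. Recall that $\phi$, as well as any nontrivial nonnegative weak solution of the equation in \eqref{eq}, is positive and of class $C^1$ in the interior of $M$ (see \cite{GV,D1}).

Fix a compact set $V$ in the interior of $M$. Let $r_0>0$ be less than half the injectivity radius of $M$, or half the distance from $V$ to $\partial\Omega$, and let $V'$ be the closed $r_0$-neighborhood of $V$. The constants in this section do not depend on $k$.

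The next lemma combines Picone's identity \cite{AH} with a variant of the hidden convexity of Dirichlet integrals (see \cite{BF}).

\begin{lem}\label{lem:pointwise}
To each nonnegative Lipschitz function $u$ supported in $V'$ one can associate a density $L(u)\ge c|Du|^p$, homogeneous of degree $p$ and vanishing on $\{u=0\}$, such that $E(u)=\int L(u)$ and the following holds: if $u^q=\sum_{i=1}^ku_i^q$ with each $u_i$ of this kind, then
\begin{equation}\label{pointwise}
L(u)\le\sum_{i=1}^k\Bigl(\frac{u_i}u\Bigr)^{q-p}L(u_i)\qquad\text{a.e. on }\{u>0\}.
\end{equation}
\end{lem}

\begin{proof}
Set $Y:=\phi^{1-p}|D\phi|^{p-2}D\phi$, which is bounded on $V'$, and
$$
G(x,\xi):=|\xi|^p-p\,Y\cdot\xi+(p-1)|Y|^{\frac p{p-1}}+\Lambda,\qquad L(u):=u^p\,G\Bigl(x,\frac{Du}u\Bigr)\quad\text{on }\{u>0\}.
$$
The function $G$ is convex in $\xi$, and $G\ge\Lambda$ by Young's inequality. Hence $G\ge c(1+|\xi|^p)$ on $V'$. Testing the equation for $\phi$ with $u^p\phi^{1-p}$ gives $E(u)=\int L(u)$.

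Now let $\theta_i:=(u_i/u)^q$. Summing over the indices with $u_i>0$, we have $\sum\theta_i=1$ and $\frac{Du}u=\sum\theta_i\frac{Du_i}{u_i}$. So \eqref{pointwise} follows from the convexity of $G$.
\end{proof}

\begin{rem}\label{rem:nec}
If $u$ solves \eqref{eq}, the same computation with $u$ in place of $\phi$ gives $E(v)\ge\int u^{q-p}|v|^p$, first for Lipschitz $v$ supported in the interior and then for all $v\in W$. Taking $v=\phi$ shows that $\Lambda>0$ is necessary for existence.
\end{rem}

Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,r_0/2]$ and to $0$ on $[r_0,\infty)$. For $x\in V$ and $\lambda\ge1$, let $U_{x,\lambda}\in\Sigma$ be the normalized multiple of
$$
\chi(d_x)\,\lambda^{\frac{n-p}p}U(\lambda d_x),\qquad d_x:={\rm dist}(x,\cdot).
$$
Define
$$
\beta:=\frac{n-p}{p-1},\qquad
\gamma_0:=\begin{cases}\min\{p,2\}&\text{if $M$ is closed,}\\ p&\text{if $M=\overline\Omega$ and }h\not\equiv0,\\ \infty&\text{if $M=\overline\Omega$ and }h\equiv0.\end{cases}
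$$
Then, uniformly for $x\in V$,
\begin{equation}\label{one}
E(U_{x,\lambda})\le S^p+C\lambda^{-\gamma}\qquad\text{for each fixed }0<\gamma<\min\{\beta,\gamma_0\}.
\end{equation}
Indeed $U(t)\sim t^{-\beta}$ and $|U'(t)|\sim t^{-\beta-1}$ for $t\ge1$, and $n-p-p\beta=-\beta$. So the cutoff costs $O(\lambda^{-\beta})$. The volume density in normal coordinates is $1+O(d_x^2)$, and $|x|^\gamma(|DU|^p+U^q)\in L^1(\R^n)$, so on a closed manifold the metric costs $O(\lambda^{-\gamma})$. Finally, if $\gamma<p$, then $\int U_{x,\lambda}^p\le C\int d_x^{\gamma-p}U_{x,\lambda}^p\le C\lambda^{-\gamma}$.

Our test functions are
$$
f_\lambda:\cB_k(V)\to\Sigma,\qquad f_\lambda\Bigl(\sum\alpha_i\delta_{x_i}\Bigr):=\Bigl(\sum\alpha_iU_{x_i,\lambda}^q\Bigr)^{1/q}.
$$
The $\ell^q$ norm on $\R^k$ is Lipschitz, and $C^1$ away from the origin, so it acts continuously on $W^{1,p}$. Thus $f_\lambda(\mu)$ is continuous in $(\lambda,\mu)$. Clearly
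\begin{equation}\label{close}
\sup_{\mu\in\cB_k(V)}\bd(\rho_{f_\lambda(\mu)},\mu)\to0\qquad\text{as }\lambda\to\infty.
\end{equation}
Also, \eqref{pointwise}, \eqref{one}, and H\"older's inequality (note that $\frac pq+\frac pn=1$) give
\begin{equation}\label{upper}
N(f_\lambda(\mu))\le(1+C\lambda^{-\gamma})\Bigl(\sum\alpha_i^{p/q}\Bigr)^{n/p}\le k\,(1+C\lambda^{-\gamma}).
\end{equation}
The last inequality is strict unless all the weights equal $1/k$.

\begin{prop}\label{prop:crowd}
Let $\theta\in(0,1]$, $C_0>0$, and let $e\ge1$ satisfy
\begin{equation}\label{exponents}
\frac1{\gamma_0}<\frac1\beta+\frac1e .
\end{equation}
The following holds for all large $k$. Let $X\subset\cB_k(V)$, and assume that the support of each $\mu\in X$ can be covered by at most $C_0r^{-e}$ sets of diameter at most $r$, for all $r\in(0,1)$. Then, for all large $\lambda$, the map
$$
f_\lambda:(X,X\cap\cB_{k-1}(V))\to(\Sigma^{k+\theta},\Sigma^k)
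$$
is zero in homology.
\end{prop}

\begin{proof}
Choose $\gamma<\min\{\beta,\gamma_0\}$ with $\frac1\gamma<\frac1\beta+\frac1e$, and then $a$ with
$$
\max\Bigl\{\frac1\gamma,\frac1e\Bigr\}<a<\frac{\beta}{e(\beta-\gamma)}.
$$
Set $\lambda_k:=k^a$ and $r:=(2C_0/k)^{1/e}$. As $k\to\infty$,
\begin{equation}\label{scales}
k\lambda_k^{-\gamma}\to0,\qquad\lambda_kr\to\infty,\qquad\lambda_k^{-\gamma}=o\bigl((\lambda_kr)^{-\beta}\bigr).
\end{equation}
By \eqref{upper}, the maps $f_\lambda$ with $\lambda\ge\lambda_k$ are homotopic maps between the pairs in the statement. Hence it suffices to prove that $N(u)<k$ for $u=f_\lambda(\mu)$, where $\lambda=\lambda_k$ and $\mu\in X$ has exactly $k$ atoms.

Divide the atoms into at most $k/2$ groups of diameter at most $r$, and discard one heaviest atom from each group. We are left with a set $I$ of at least $k/2$ indices. For each $i\in I$ there is $j\ne i$ with $\alpha_j\ge\alpha_i$ and ${\rm dist}(x_i,x_j)\le r$.

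Write $u_i:=\alpha_i^{1/q}U_{x_i,\lambda}$. For $i\in I$, on the annulus $\{r\le d_{x_i}\le2r\}$ we have $u_j\ge cu_i$, and therefore $(u_i/u)^{q-p}\le1-c$. The integral of $L(U_{x_i,\lambda})\ge c|DU_{x_i,\lambda}|^p$ over this annulus is at least $c(\lambda r)^{-\beta}$. So the nonnegative numbers
$$
e_i:=S^{-p}\int_{\{u>0\}}(u_i/u)^{q-p}L(U_{x_i,\lambda})
$$
satisfy $e_i\le1+C\lambda^{-\gamma}$ for all $i$ and, by \eqref{scales}, $e_i\le1-c(\lambda r)^{-\beta}$ for $i\in I$. Using \eqref{pointwise} and H\"older's inequality, we conclude that
$$
N(u)\le\Bigl(\sum\alpha_i^{p/q}e_i\Bigr)^{n/p}\le\sum e_i^{n/p}\le k+Ck\lambda^{-\gamma}-ck(\lambda r)^{-\beta}<k.\qedhere
$$
\end{proof}

Since $\gamma_0>1$, condition \eqref{exponents} always holds for $e=1$.

\section{Remainder terms and repulsion}\label{sec:lower}

Fix an exponent $s$ such that
\begin{equation}\label{s}
p\le s<q,\qquad s>\frac{n(p-1)}{n-p}.
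\end{equation}
We say that $y\in M$ is \emph{repulsive} (for this $s$) if there are $r,\kappa>0$ such that
\begin{equation}\label{local}
E(v)\ge S^p\|v\|_q^p+\kappa\|v\|_s^p\qquad\text{for all $v\in W$ supported in $B(y,r)$.}
\end{equation}
Repulsive points form a relatively open subset of $M$. The following lemma is proved in the appendix.

\begin{lem}\label{lem:examples}
The point $y$ is repulsive in each of the following cases:
\begin{enumerate}
\item[(i)] $M$ is closed, $p<2$, $n>p^2$, and $h(y)>0$;
\item[(ii)] $M$ is closed, $p=2$, $n\ge5$, and $h(y)>c_nR(y)$;
\item[(iii)] $M$ is closed, $2<p<\frac{n+2}3$, and $R(y)<0$;
\item[(iv)] $M=\overline\Omega$, $n>p^2$, and $h(y)>0$.
\end{enumerate}
One can take $s=\frac{np}{n+2-p}$ in {\rm(iii)}, and $s=p$ otherwise.
\end{lem}

We now show that the remainder in \eqref{local} is stronger than the attraction between separated bubbles.

\begin{prop}\label{prop:repulsion}
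Let $y_1,\dots,y_k$ be distinct repulsive points and $r>0$. Let $u_j\in\Sigma$ satisfy $\rho_{u_j}\to\frac1k\sum\delta_{y_i}$ and
\begin{equation}\label{balanced}
\rho_{u_j}\Bigl(M\setminus\bigcup_{l\ne i}B(y_l,r)\Bigr)\ge\frac1k\qquad\text{for }i=1,\dots,k.
\end{equation}
Then $N(u_j)\ge k$ for all large $j$.
\end{prop}

\begin{proof}
Decreasing $r$ preserves \eqref{balanced}. So we can assume that the balls $B(y_i,3r)$ are disjoint and that \eqref{local} holds in each of them. Suppose that $E(u)<S^pk^{p/n}$ along a subsequence $u=u_j$. Constants will not depend on $j$. Set
$$
A:=M\setminus\bigcup_iB(y_i,r),\qquad m:=\|u\|_s.
$$
Since $s<q$ and $\rho_u$ concentrates on a null set, $m\to0$. We shall use twice that
\begin{equation}\label{elementary}
x^{p/q}\ge k^{-p/q}(1-kt)\qquad\text{whenever }x,t\ge0\text{ and }x\ge\tfrac1k-t.
\end{equation}

\smallskip
\noindent$\bullet$ {\it Step 1: localization.}
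Let $\zeta:M\to[0,1]$ be smooth and equal to $1$ outside the balls $B(y_i,2r)$. Write $\eta:=1-\zeta^p=\sum\eta_i$, with $\eta_i$ supported in the closure of $B(y_i,2r)$. For $0\le v\in W$, convexity gives, on $\{\zeta>0\}$,
$$
|D(\eta v)|^p\le\Bigl(\eta|Dv|+\zeta^p\,\frac{p\,v|D\zeta|}\zeta\Bigr)^p\le\eta|Dv|^p+p^pv^p|D\zeta|^p.
$$
Also $\zeta^p|Dv|^p\ge2^{1-p}|D(\zeta v)|^p-v^p|D\zeta|^p$. Applying \eqref{local} to each $\eta_iv$ and the Sobolev inequality to $\zeta v$, we obtain
\begin{equation}\label{split}
E(v)\ge\sum_i\bigl(S^p\|\eta_iv\|_q^p+\kappa\|\eta_iv\|_s^p\bigr)+c\|\zeta v\|_q^p-C\int_{\{\zeta>0\}}v^p.
\end{equation}

\smallskip
\noindent$\bullet$ {\it Step 2: we show that}
\begin{equation}\label{outer}
\|u\|_{L^q(A)}\le Cm,\qquad\int_M u^{q-1}=o(m^{p-1}).
\end{equation}
Take $\zeta=1$ on $A$ and $\zeta=0$ on the balls $B(y_i,r/2)$. On $A\cup B(y_i,r)$ we have $1-\eta_i^q\le q\zeta^p$. So \eqref{balanced} and H\"older's inequality give
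$$
\|\eta_iu\|_q^q\ge\frac1k-q\int\zeta^pu^q\ge\frac1k-q\,\rho_u(\{\zeta>0\})^{p/n}\|\zeta u\|_q^p=\frac1k-o(1)\|\zeta u\|_q^p.
$$
By \eqref{split} and \eqref{elementary},
$$
S^pk^{p/n}>E(u)\ge S^pk^{p/n}+(c-o(1))\|\zeta u\|_q^p-Cm^p,
$$
which yields the first bound in \eqref{outer}.

If $s\ge q-1$, then $\int u^{q-1}\le Cm^{q-1}$. If $s<q-1$, interpolation gives $\int u^{q-1}\le m^{s/(q-s)}$, and $\frac s{q-s}>p-1$ by \eqref{s}. This proves the second bound.

\smallskip
\noindent$\bullet$ {\it Step 3: conclusion.}
Let $J$ be a large integer. Since $\sum_{l\ge0}2^lm\,1_{\{u>2^lm\}}\le2u$, there is $t=2^lm$, with $J\le l<2J$, such that
$$
t\int_{\{u>t\}}u^{p-1}\le\frac2J\int u^p\le\frac CJm^p.
$$
Write $u=v+w$, where $v:=(u-t)_+$ and $w:=\min\{u,t\}$. The Dirichlet integral splits exactly, and $0\le u^p-v^p-w^p\le p\,t\,u^{p-1}1_{\{u>t\}}$. Hence, by coercivity,
\begin{equation}\label{levels}
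E(u)\ge E(v)+c\|w\|_s^p-CJ^{-1}m^p.
\end{equation}
We apply \eqref{split} to $v$, now with $\zeta=0$ on the balls $B(y_i,r)$. By \eqref{balanced} and \eqref{outer}, for fixed $J$,
$$
\|\eta_iv\|_q^q\ge\int_{B(y_i,r)}v^q\ge\frac1k-Cm^q-qt\int u^{q-1}=\frac1k-o(m^p).
$$
Therefore
$$
E(v)\ge S^pk^{p/n}+c\|v\|_s^p-C\|v\|_{L^s(A)}^p-o(m^p).
$$
Moreover $|\{u>t\}|\le2^{-Js}$, so that $\|v\|_{L^s(A)}\le C2^{-J(1-s/q)}m$ by \eqref{outer}. Since $\|v\|_s+\|w\|_s\ge m$, \eqref{levels} gives
$$
E(u)\ge S^pk^{p/n}+\bigl(c-CJ^{-1}-C2^{-Jp(1-s/q)}-o(1)\bigr)m^p,
$$
with $c,C$ independent of $J$. Choosing first $J$ and then $j$ large, we reach a contradiction.
\end{proof}

\section{Cycles of atomic measures}\label{sec:top}

In this section $\ell$ is a prime, and (co)homology has coefficients in $\F:=\Z/\ell$. By means of a smooth triangulation we identify $M$, in a bi-Lipschitz way, with a polyhedron in some $\R^m$. We fix a simplicial cycle
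$$
z=\sum_Tc_T\,T
$$
of dimension $d\ge1$ whose support $V$ lies in the interior of $M$. After subdivision, every homology class has such a representative.

We recall some standard facts. If $(X,X')$ is a compact semialgebraic pair, then $H_*(X,X')$ is the Borel--Moore homology of $X\setminus X'$. In particular $H^*(X\setminus X')$ acts on it by cap product. If $C\subset A\subset X\setminus X'$, with $C$ compact and $A$ open, a class $Q$ has a restriction $Q|_C\in H_*(A,A\setminus C)$, compatible with cap products. A class of top dimension amounts to multiplicities on the oriented top strata which cancel along the strata of codimension one. All this applies to $\cB_k(V)$, which is embedded as a compact semialgebraic set by the moments of order at most $2k$.

\subsection{Two families of cycles}
Choose a linear map $\pi:\R^m\to\R^{d-1}$ that is injective on each $(d-1)$-simplex of $V$. Each fiber of $\pi$ meets a $d$-simplex $T$ of $V$ at most in a segment. We denote its unit direction by $e_T$, with the sign for which $(\pi(x),x\cdot e_T)$ are positive coordinates on $T$. Define
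$$
X_k:=\{\mu\in\cB_k(V):\ \text{the support of $\mu$ lies in one fiber of }\pi\}.
$$
Then $\cB_k(V)$ satisfies the covering assumption of Proposition~\ref{prop:crowd} with $e=d$, and $X_k$ satisfies it with $e=1$. In both cases $C_0$ does not depend on $k$.

Call $\mu\in\cC_k(V)$ \emph{generic} if each atom $x_i$ is interior to a $d$-simplex $T_i$. Let $\Delta$ be the open simplex of the weights. Near a generic measure we orient $\cB_k(V)$ as $T_1\times\dots\times T_k\times\Delta$, and $X_k$ by the coordinates
$$
\bigl(\pi(x_1),\,x_1\cdot e_{T_1},\dots,x_k\cdot e_{T_k},\,\alpha\bigr)\in\R^{d-1}\times\R^k\times\Delta.
$$

\begin{lem}\label{lem:cycles}
The multiplicities $c_{T_1}\cdots c_{T_k}$ define a class $Q_k\in H_{d+2k-2}(X_k,X_{k-1})$. If $\ell=2$ or $d$ is odd, they also define a class $w_k\in H_{k(d+1)-1}(\cB_k(V),\cB_{k-1}(V))$.
\end{lem}

\begin{proof}
Exchanging two labels reverses the orientation of $\Delta$. So it preserves the orientation of $X_k$, and multiplies that of $\cB_k(V)$ by $(-1)^{d+1}$. Hence the chains are well defined.

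The non-generic measures with $k$ atoms form a set of codimension at least two, except for those with one atom, say $x_1$, interior to a $(d-1)$-simplex and all the others interior to $d$-simplices. Near such a measure each of the two spaces is the product of $V$, for the position of $x_1$, with an open subset of a Euclidean space. There our chain is a multiple of the product of $z$ with this open set, so it has no boundary.
\end{proof}

Given $\omega\in H^d(M)$, represent it by a map $\varphi$ from $M$ to a topological abelian group of type $K(\F,d)$. The map $\frac1k\sum\delta_{x_i}\mapsto\sum\varphi(x_i)$ defines a class $\omega_k\in H^d(\cS_k)$. We use the same symbol for its pullback to $\cC_k(V)$ under $\mu\mapsto\bar\mu$. When $\ell=2$ and $V$ is a manifold, the next formula is the one used in \cite{BC}.

\begin{lem}\label{lem:boundary}
Let $k\ge2$, and assume that $\ell=2$ or $d$ is odd. Then
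$$
\partial(\omega_k\cap w_k)=\pm\langle\omega,z\rangle\,w_{k-1}\qquad\text{in }H_*(\cB_{k-1}(V),\cB_{k-2}(V)).
$$
\end{lem}

\begin{proof}
Both sides have top dimension, so it suffices to compare them near a generic measure with atoms $x_1,\dots,x_{k-1}$. Take small disjoint open discs $D_i\subset V$ around these points. After a homotopy, $\varphi|_V$ vanishes in a neighborhood of $\bigcup\overline{D_i}$. Let $O\subset\cB_k(V)$ be the open set of measures that charge every $D_i$, and let $O':=O\cap\cB_{k-1}(V)$.

A measure in $O\setminus O'$ has at most one atom $x$ outside $\bigcup\overline{D_i}$. Those having such an atom form the open set
$$
\Bigl\{(1-t)\mu'+t\delta_x:\ \mu'\in O',\ 0<t<1,\ x\in V\setminus\textstyle\bigcup\overline{D_i}\Bigr\}.
$$
On this product $w_k=\pm w_{k-1}\times(0,1)\times z$, and the map defining $\omega_k$ equals $\varphi(x)$. On a neighborhood of the rest of $O\setminus O'$ this map vanishes. Hence on $O\setminus O'$ we have
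$$
\omega_k\cap w_k=\pm w_{k-1}\times(0,1)\times z_0,
$$
where $z_0$ is a $0$-cycle in $V\setminus\bigcup\overline{D_i}$ of total multiplicity $\langle\omega,z\rangle$. The signs depend only on $k$ and $d$. Taking the boundary at $t=0$ gives the formula on $O'$.
\end{proof}

\subsection{Nontriviality of $Q_k$}
For $\mu\in\cC_k(\R^m)$ let $b(\mu):=\frac1k\sum x_i$, and let $\sigma(\mu)$ be the translate of $\mu$ by $-b(\mu)$. It belongs to the manifold $\cC^0:=\{\mu\in\cC_k(\R^m):b(\mu)=0\}$. Given a unit vector $e$, the measures in $\cC^0$ supported on the line $\R e$ form a closed submanifold $\Gamma_e\cong\R^{2k-2}$. We orient it by the coordinates $x_i\cdot e$ and the weights. Since $SO(m)$ is connected, its Borel--Moore class $[\Gamma]$ does not depend on $e$.

The next lemma is essentially classical \cite{Fu,Va,BZ}, and we include the proof.

\begin{lem}\label{lem:line}
Let $k\geq2$ be a power of $\ell$, and $\delta>0$. There are a compact set $K\subset\cC^0$ and a class $\tau\in H^{2k-2}(\cC^0,\cC^0\setminus K)$ with $\langle\tau,[\Gamma]\rangle=1$, such that each $\mu\in K$ has equal weights and support of diameter less than $\delta$.
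\end{lem}

\begin{proof}
Order the atoms lexicographically, and write $x_{i+1}-x_i=(0,\dots,0,t,*,\dots,*)$ with $t>0$ and $a_i-1$ arbitrary entries. Prescribing $a_1,\dots,a_{k-1}\in\{1,\dots,m\}$ defines an open cell of dimension $k-1+\sum a_i$. The frontier of each cell lies in cells of lower dimension, so these cells compute the Borel--Moore homology of $\cC^0$.

The only cell of dimension $2k-2$ is $\Gamma_{e_m}$. A cell of dimension $2k-1$ consists of the measures with $j$ atoms on a line of direction $e_m$, and $k-j$ atoms on its translate by $te_{m-1}$, where $t>0$ and $0<j<k$. As $t\to0$ it approaches each point of $\Gamma_{e_m}$ along $\binom kj$ sheets. The coordinates on two sheets differ by a permutation applied both to the heights and to the weights, and this preserves orientation. So the boundary of the cell is $\pm\binom kj\Gamma_{e_m}$, which is zero modulo $\ell$.

Thus $[\Gamma]\ne0$, and it pairs to $1$ with some $\tau\in H_c^{2k-2}(\cC^0)$. The weights make $\cC^0$ a bundle of open simplices, whose zero section consists of the measures with equal weights. By the Thom isomorphism, $\tau$ comes from $H^*(\cC^0,\cC^0\setminus K)$ for a compact subset $K$ of the zero section. Finally, dilations of $\R^m$ preserve $[\Gamma]$, so we can shrink the supports.
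\end{proof}

\begin{prop}\label{prop:detect}
Let $Z\subset O\subset M$, with $Z$ compact and $O$ relatively open. Assume that $\langle\omega,z\rangle\ne0$ for some $\omega\in H^d(M,M\setminus Z)$, and let $k\geq2$ be a power of $\ell$. Then there is a compact set $\cK\subset\cS_k\cap\cC_k(O)$ such that $Q_k$ has nonzero image in $H_*(\cC_k(M),\cC_k(M)\setminus\cK)$.
\end{prop}

\begin{proof}
Fix retractions $r_M$ and $r_V$ of neighborhoods in $\R^m$ onto $M$ and $V$. Let $\cC_\delta\subset\cC_k(M)$ be the open set of measures whose support has diameter less than $\delta$, with $\delta$ small, and take $K,\tau$ from Lemma~\ref{lem:line}. The set
$$
\cK:=\{\mu\in\cC_\delta:\ \sigma(\mu)\in K,\ r_M(b(\mu))\in Z\}
$$
is compact, and it lies in $\cS_k\cap\cC_k(O)$ if $\delta$ is small. By excision,
$$
\Theta:=(r_M\circ b)^*\omega\cup\sigma^*\tau\in H^{d+2k-2}(\cC_k(M),\cC_k(M)\setminus\cK).
$$
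It suffices to show that $\langle\Theta,Q_k\rangle\ne0$.

Since $\sigma^*\tau$ has compact support in $\cC_\delta$, the class $\sigma^*\tau\cap Q_k$ belongs to the ordinary homology group $H_d(X_k\cap\cC_\delta)$. Let $z'\in H_d(V)$ be its image under $r_V\circ b$. As $V$ has dimension $d$, $z'$ is a simplicial cycle. Its coefficient on $T$ can be computed over a disc $D\subset T$ around the barycenter, fixed independently of $\delta$. For small $\delta$, the measures in $X_k\cap\cC_\delta$ lying over $D$ have all their atoms in $T$, on a line of direction $e_T$. So $(b,\sigma)$ identifies the set of these measures with
$$
D\times\{\mu\in\Gamma_{e_T}:\ {\rm diam}({\rm supp}\,\mu)<\delta\},
$$
and there $Q_k$ has multiplicity $c_T^k=c_T$. The coefficient of $z'$ on $T$ is thus $\pm c_T\langle\tau,[\Gamma]\rangle=\pm c_T$, with a sign depending only on $k$ and $d$. That is, $z'=\pm z$.

On $X_k\cap\cC_\delta$ the maps $r_M\circ b$ and $r_V\circ b$ are uniformly close, hence homotopic in $M$. Therefore $\langle\Theta,Q_k\rangle=\pm\langle\omega,z\rangle\ne0$.
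\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Let $\mathcal E\subset W$ be the set of solutions of \eqref{eq}. Note that $N(u)=S^{-n}\int u^q$ for $u\in\mathcal E$, and set $N(0):=0$. We use the global compactness theorem in the following form.

\begin{prop}\label{prop:struwe}
Let $u_j\in\Sigma$ satisfy $N(u_j)\to\nu$ and $N'(u_j)\to0$ in $W^*$. Then there are $u_0\in\mathcal E\cup\{0\}$, an integer $l\ge0$, and points $x_1,\dots,x_l\in M$, not necessarily distinct, such that along a subsequence
$$
\nu\rho_{u_j}\rightharpoonup S^{-n}u_0^q\,dx+\sum_{i=1}^l\delta_{x_i}.
$$
In particular $\nu=N(u_0)+l$.
\end{prop}

This follows from Struwe's decomposition \cite{St} of the Palais--Smale sequence $E(u_j)^{\frac1{q-p}}u_j$. For general $p$, see \cite{MW} on domains and \cite{Sa} on closed manifolds. Each profile is a nonnegative finite-energy solution of $-\Delta_pv=v^{q-1}$, either in $\R^n$ or in a half-space with zero boundary values. The second alternative is excluded in \cite{MW}. In the first one $v$ is a multiple of a bubble by \cite{DMMS,Ve,Sci}, so that $\int v^q=S^n$.

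\subsection{Deformation of the sublevel sets}
We shall argue by contradiction from the assumption
\begin{equation}\label{F}
\text{$\mathcal E$ is compact in $W$ (possibly empty) and $N(\mathcal E)$ is finite.}
\end{equation}
Under \eqref{F}, fix $\theta\in(0,1]$ such that $N(\mathcal E)+\Z$ does not meet $(0,\theta)$. If $\mathcal E=\emptyset$ we take $\theta=1$. Given $k\ge1$ and $\ez>0$, set
$$
\cP_\ez:=\{\rho\in\cP:\bd(\rho,\cS_k)<\ez\},\qquad D_\ez:=\{u\in\Sigma:\rho_u\in\cP_\ez\}.
$$
Let $(X,X')$ be either $(\cB_k(V),\cB_{k-1}(V))$ or $(X_k,X_{k-1})$, and consider the open set
$$
A:=\Bigl\{\mu\in X\setminus X':\ {\rm diam}(M)\sum\bigl|\alpha_i-\tfrac1k\bigr|<\tfrac\ez4\Bigr\}.
$$
By \eqref{close} and \eqref{upper}, for large $\lambda$ we have
\begin{equation}\label{A}
\bd(\rho_{f_\lambda(\mu)},\bar\mu)<\ez/2\quad\text{for }\mu\in A,\qquad f_\lambda(X\setminus A)\subset\Sigma^k.
\end{equation}
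In particular, $C_\lambda:=\{\mu\in X:N(f_\lambda(\mu))\ge k\}$ is a compact subset of $A$.

\begin{lem}\label{lem:deform}
Assume \eqref{F} and fix $k$. The following holds for all small $\ez$ and all $\lambda$ large enough, depending on $\ez$. If $f_\lambda$ maps $Q\in H_*(X,X')$ to zero in $H_*(\Sigma^{k+\theta},\Sigma^k)$, then
$$
(f_\lambda)_*(Q|_C)=0\qquad\text{in }H_*(D_\ez,D_\ez\cap\Sigma^k)
$$
for every compact set $C$ with $C_\lambda\subset C\subset A$.

Moreover, if $\mathcal E=\emptyset$, then $\Sigma^1=\emptyset$.
\end{lem}

\begin{proof}
All sublevel sets below are taken in $\Sigma$.

\smallskip
\noindent$\bullet$ {\it Step 1: a descent map.}
Let $\vartheta:\{N\le b\}\to[0,1]$ be continuous, with $\|N'\|>c>0$ on its support. A partition of unity gives on this support a continuous map $u\mapsto v(u)\in W$ with $\|v(u)\|_W\le1$ and $N'(u)v(u)>c$. Define
$$
\Phi_t(u):=\frac{|u-t\vartheta(u)v(u)|}{\|u-t\vartheta(u)v(u)\|_q}\in\Sigma.
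$$
The set $\{N\le b\}$ is bounded in $W$, and $N'$ is uniformly continuous on bounded sets where $\|u\|_q\ge\frac12$. So there is $t_0>0$ such that
\begin{equation}\label{descent}
N(\Phi_t(u))\le N(u)-\tfrac12c\,t\,\vartheta(u),\qquad\bd(\rho_{\Phi_t(u)},\rho_u)\le Ct\qquad\text{for }0\le t\le t_0.
\end{equation}
If $\mathcal E=\emptyset$ and $\inf N<b<1$, then, as $\inf N>0$, Proposition~\ref{prop:struwe} allows the choice $\vartheta\equiv1$. In that case \eqref{descent} contradicts the definition of $\inf N$. This proves the last assertion.

\smallskip
\noindent$\bullet$ {\it Step 2: near the level $k$.}
By \eqref{F}, the limits of $\rho_{u_j}$ in Proposition~\ref{prop:struwe} with $\nu=k$ and $u_0\ne0$ lie in a compact subset of $\cP$ disjoint from $\cS_k$. Hence, for small $\ez$, there is $\eta_0>0$ such that $\|N'\|$ is bounded away from zero where
$$
|N(u)-k|\le2\eta_0\qquad\text{and}\qquad\ez/4\le\bd(\rho_u,\cS_k)\le2\ez.
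$$
Take $\vartheta$ supported in this set, and equal to $1$ where $|N(u)-k|\le\eta_0$ and $|\bd(\rho_u,\cS_k)-\ez|\le\ez/2$. Fix $t_1\in(0,t_0]$ with $Ct_1<\ez/2$. By \eqref{descent}, for some $\eta\in(0,\theta/2)$ the map $\Phi_{t_1}$ sends $\{N\le k+2\eta\}$ into
$$
\mathcal U:=\Sigma^k\cup\{u\in\Sigma:\bd(\rho_u,\cS_k)\ne\ez\}.
$$
Take $\lambda$ so large that \eqref{A} holds and $N\circ f_\lambda\le k+\eta$. Then $\Phi_t\circ f_\lambda$, $0\le t\le t_1$, is a homotopy of maps $(X,X')\to(\mathcal U,\Sigma^k)$.

\smallskip
\noindent$\bullet$ {\it Step 3: conclusion.}
Since chains have compact support, $(f_\lambda)_*Q$ vanishes in $H_*(\{N\le b\},\Sigma^k)$ for some $b\in(k+2\eta,k+\theta)$. By Proposition~\ref{prop:struwe} and the choice of $\theta$, $\|N'\|$ is bounded away from zero on $\{k+\eta\le N\le b\}$. Iterating a descent map finitely many times, we get a continuous map
$$
\Psi:\{N\le b\}\to\{N\le k+2\eta\}
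$$
which does not increase $N$ and is the identity on $\{N\le k+\eta\}$. Applying $\Phi_{t_1}\circ\Psi$ and using Step 2, we find that $(f_\lambda)_*Q=0$ in $H_*(\mathcal U,\Sigma^k)$.

The set $D_\ez$ is open and closed in $\{\bd(\rho_u,\cS_k)\ne\ez\}$. So, by excision, $H_*(D_\ez,D_\ez\cap\Sigma^k)$ injects into $H_*(\mathcal U,\Sigma^k)$. This injection takes $(f_\lambda)_*(Q|_C)$ to $(f_\lambda)_*Q$, and the lemma follows.
\end{proof}

\subsection{Two criteria}
The first one is obtained by inserting Proposition~\ref{prop:crowd} into the induction of Bahri and Coron.

\begin{thm}\label{thm:first}
Let $E$ be coercive and $H_d(M;\Z/\ell)\ne0$, where $d\ge1$ and either $\ell=2$ or $d$ is odd. If $\frac1{\gamma_0}<\frac1\beta+\frac1d$, and in particular if $\beta\le\gamma_0$, then \eqref{eq} has a solution.
\end{thm}

\begin{proof}
Suppose that $\mathcal E=\emptyset$, and choose $z$ and $\omega\in H^d(M)$ with $\langle\omega,z\rangle\ne0$. Consider the statement
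\begin{equation}\tag{$P_k$}
(f_\lambda)_*w_k=0\quad\text{in }H_*(\Sigma^{k+1},\Sigma^k)\quad\text{for all large }\lambda.
\end{equation}
It holds for large $k$ by Proposition~\ref{prop:crowd}.

Assume $(P_k)$. As $\cS_k$ is a compact polyhedron, for small $\ez$ it is a retract of $\cP_\ez$. So $\omega_k$ extends to $\cP_\ez$, and pulls back to a class $\tilde\omega_k\in H^d(D_\ez)$. By \eqref{A}, for $\mu\in A$ the segment from $\rho_{f_\lambda(\mu)}$ to $\bar\mu$ stays in $\cP_\ez$. Thus $f_\lambda^*\tilde\omega_k=\omega_k$ on $A$. By Lemma~\ref{lem:deform}, with $C=C_\lambda$,
\begin{equation}\label{cap}
(f_\lambda)_*\bigl((\omega_k\cap w_k)|_C\bigr)=\tilde\omega_k\cap(f_\lambda)_*(w_k|_C)=0.
\end{equation}
In other words, $f_\lambda$ maps $\omega_k\cap w_k$ to zero in $H_*(D_\ez\cup\Sigma^k,\Sigma^k)$.

If $k\ge2$, we apply the boundary map of the triple $(D_\ez\cup\Sigma^k,\Sigma^k,\Sigma^{k-1})$, and Lemma~\ref{lem:boundary} gives $(P_{k-1})$. Hence $(P_1)$ holds. But $w_1=z$ and $\Sigma^1=\emptyset$. So for $k=1$ the left hand side of \eqref{cap} is a class in $H_0(D_\ez)$ of total multiplicity $\langle\omega,z\rangle\ne0$, a contradiction.
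\end{proof}

The second criterion has no restriction on $d$.

\begin{thm}\label{thm:second}
Let $E$ be coercive, let $s$ satisfy \eqref{s}, and let $Z\subset M$ be a compact set of repulsive points. Assume that the map $H_d(M;\Z/\ell)\to H_d(M,M\setminus Z;\Z/\ell)$ is nonzero for some $d\ge1$ and some prime $\ell$. Then \eqref{F} is false. In particular, \eqref{eq} has infinitely many solutions.
\end{thm}

\begin{proof}
Assume \eqref{F}. Choose $z$ and $\omega\in H^d(M,M\setminus Z)$ with $\langle\omega,z\rangle\ne0$. Fix a power $k$ of $\ell$ so large that Proposition~\ref{prop:crowd} applies to $X=X_k$, with $e=1$. Then
\begin{equation}\label{zero}
(f_\lambda)_*Q_k=0\quad\text{in }H_*(\Sigma^{k+\theta},\Sigma^k)\quad\text{for all large }\lambda.
\end{equation}
Let $\cK$ be given by Proposition~\ref{prop:detect}, with $O$ the set of repulsive points.

\smallskip
\noindent$\bullet$ {\it Step 1: centers and weights.}
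The space of $k$-point subsets of $M$ is a topological manifold, possibly with boundary, hence an absolute neighborhood retract. Also, $\cC_k(M)$ is closed in $\cP\setminus\cB_{k-1}(M)$. So on a compact neighborhood $\mathcal G\subset\cP\setminus\cB_{k-1}(M)$ of $\cK$ there is a continuous map $\rho\mapsto\{y_1(\rho),\dots,y_k(\rho)\}$ which assigns to each $\rho\in\mathcal G\cap\cC_k(M)$ its support.

Let $r>0$ be such that these points are always more than $6r$ apart. Set $\chi_i:=\psi({\rm dist}(\cdot,y_i(\rho)))$, where $\psi$ is continuous with values in $[0,1]$, equals $1$ on $[0,2r]$, and vanishes on $[3r,\infty)$. Define
$$
\Pi(\rho):=\sum_im_i\delta_{y_i(\rho)},\qquad m_i:=\int\Bigl(\chi_i+\frac1k\bigl(1-\textstyle\sum_l\chi_l\bigr)\Bigr)d\rho.
$$
After shrinking $\mathcal G$, this is a continuous map $\Pi:\mathcal G\to\cC_k(M)$, equal to the identity on $\mathcal G\cap\cC_k(M)$. Moreover
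\begin{equation}\label{weights}
m_i\le\rho\Bigl(M\setminus\bigcup_{l\ne i}B(y_l(\rho),2r)\Bigr).
\end{equation}

\smallskip
\noindent$\bullet$ {\it Step 2: a barrier for $\Sigma^k$.}
The set $\mathcal H:=\Pi^{-1}(\cK)$ is compact, and $\mathcal H\cap\cB_k(M)=\cK$. Hence, for small $\ez$, the set $\mathcal H\cap\cP_\ez$ lies in any given neighborhood of $\cK$, and in particular in the interior of $\mathcal G$. We claim that, for small $\ez$,
$$
u\in D_\ez,\quad\rho_u\in\mathcal H\qquad\Longrightarrow\qquad N(u)\ge k.
$$
Otherwise there are $u_j\in\Sigma^k$ with $\rho_{u_j}\in\mathcal H$ and $\rho_{u_j}\to\frac1k\sum\delta_{y_i}\in\cK$. All the weights of $\Pi(\rho_{u_j})$ equal $1/k$, so \eqref{weights} implies \eqref{balanced} for large $j$. This contradicts Proposition~\ref{prop:repulsion}.

Thanks to the claim, the map $u\mapsto\rho_u$, excision, and $\Pi$ induce homomorphisms
\begin{equation}\label{chain}
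H_*(D_\ez,D_\ez\cap\Sigma^k)\longrightarrow H_*(\cP_\ez,\cP_\ez\setminus\mathcal H)\longrightarrow H_*(\cC_k(M),\cC_k(M)\setminus\cK).
\end{equation}

\smallskip
\noindent$\bullet$ {\it Step 3: conclusion.}
Fix a small $\ez$ and a compact neighborhood $C'\subset A$ of $\cK\cap X_k$ in $X_k$. Set $C:=C'\cup C_\lambda$. The set $X_k\setminus C'$ is at positive distance from $\mathcal H$. So, by \eqref{close}, for large $\lambda$ the formula
$$
(t,\mu)\mapsto(1-t)\rho_{f_\lambda(\mu)}+t\mu
$$
defines a homotopy of maps $(A,A\setminus C)\to(\cP_\ez,\cP_\ez\setminus\mathcal H)$. Consequently \eqref{chain} takes $(f_\lambda)_*(Q_k|_C)$ to the image of $Q_k$, which is nonzero by Proposition~\ref{prop:detect}. But $(f_\lambda)_*(Q_k|_C)=0$ by \eqref{zero} and Lemma~\ref{lem:deform}, a contradiction.
\end{proof}

\subsection{Conclusion}
By the universal coefficient theorem, if $H_d(\Omega;\Z)$ has a free part or $2$-torsion, then $H_d(\Omega;\Z/2)\ne0$. If it has $\ell$-torsion, then both $H_d(\Omega;\Z/\ell)$ and $H_{d+1}(\Omega;\Z/\ell)$ are nonzero. So the domains in Theorem~\ref{thm:domain} satisfy the topological assumption of Theorem~\ref{thm:first}, and that of Theorem~\ref{thm:second} with $Z=\overline\Omega$. A closed manifold satisfies both, with $\ell=2$, $d=n$, and $Z$ any single point.

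\begin{proof}[Proof of Theorem~\ref{thm:many}]
In case (i), $h$ is positive somewhere because $E(1)>0$. Thus in all four cases Lemma~\ref{lem:examples} and Theorem~\ref{thm:second} show that \eqref{F} is false.

In case (ii), suppose that $\mathcal E$ is bounded in $L^\infty$, and fix $t>n$. By coercivity, elliptic estimates, and the strong maximum principle, $\mathcal E$ is a compact subset of the open cone of positive functions in $W^{2,t}(M)$. On this cone, $u\mapsto-\Delta u+hu-u^{q-1}\in L^t(M)$ is a real-analytic Fredholm map. By Lyapunov--Schmidt reduction, $\mathcal E$ is locally a finite-dimensional real-analytic set, so nearby points of $\mathcal E$ are joined in $\mathcal E$ by piecewise analytic arcs. As $N'=0$ on $\mathcal E$, the function $N$ is locally constant there. This gives \eqref{F}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
By Remark~\ref{rem:nec} we only need to prove existence. If $h=0$ or $n\le p^2$, then $\beta\le\gamma_0$ and Theorem~\ref{thm:first} applies. Let $n>p^2$, that is, $\beta>p$. If $h>0$ we use Theorem~\ref{thm:many}. If $h<0$ then, as in \cite{BN,GV}, for $p<\gamma<\beta$ and $\lambda$ large,
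$$
E(U_{x,\lambda})\le S^p+C\lambda^{-\gamma}-c\lambda^{-p}<S^p.
$$
So $\Sigma^1\ne\emptyset$, and $\mathcal E\ne\emptyset$ by Lemma~\ref{lem:deform}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Again we only need to prove existence. If $\beta\le\min\{p,2\}$, Theorem~\ref{thm:first} applies. Three cases remain.

\smallskip
\noindent$\bullet$ {\it The case $p<2$, $n>p^2$.} This is contained in Theorem~\ref{thm:many}.

\smallskip
\noindent$\bullet$ {\it The case $p=2$, $n\ge5$.} If $h>c_nR$ somewhere we use Theorem~\ref{thm:many}. If $h<c_nR$ somewhere, a solution exists by \cite{A2}. If $h\equiv c_nR$, then \eqref{eq} is the Yamabe equation, solved in \cite{A2,Sch}.

\smallskip
\noindent$\bullet$ {\it The case $2<p<\frac{n+2}3$.} If $R<0$ somewhere we use Theorem~\ref{thm:many}. Otherwise $R(y)>0$ for some $y$, and we argue as in \cite{D1}. Since $p>2$ and $\beta>2$, expanding the volume density at $y$ gives
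$$
E(U_{y,\lambda})=S^p-\frac{R(y)}{6n\lambda^2}\int_{\R^n}|x|^2\Bigl(|DU|^p-\frac pqS^pU^q\Bigr)dx+o(\lambda^{-2}).
$$
Testing $-\Delta_pU=S^pU^{q-1}$ with $|x|^2U$, we get $\int|x|^2|DU|^p>S^p\int|x|^2U^q$. So $\Sigma^1\ne\emptyset$, and we conclude by Lemma~\ref{lem:deform}.
\end{proof}

\appendix
\section{Local Sobolev inequalities}

\begin{proof}[Proof of Lemma~\ref{lem:examples}]
The second condition in \eqref{s} reads $n>p^2$ when $s=p$, and $n>3p-2$ when $s=\frac{np}{n+2-p}$. So \eqref{s} holds in every case. Case (iv) follows at once from the Sobolev inequality in $\R^n$.

In the other cases we may assume that $v\ge0$ is Lipschitz. We use Druet's theorem \cite{D2}: \emph{if $R(y)<n(n-1)K$, then every smooth set contained in a small enough ball around $y$ has perimeter at least that of a ball of equal volume in the space form of curvature $K$.}

\smallskip
\noindent$\bullet$ {\it Case} (ii).
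Choose $K$ with $c_nR(y)<\frac{n(n-2)}4K<h(y)$. Symmetrization into the space form does not increase the Dirichlet integral. The conformal Sobolev inequality there gives
$$
\int|Dv|^2+\frac{n(n-2)}4K\int v^2\ge S^2\|v\|_q^2,
$$
and \eqref{local} follows for small $r$.

\smallskip
For (i) and (iii), let $v^*$ be the radial nonincreasing function on $\R^n$ equimeasurable with $v$. For small $r$ it is supported in $B_{2r}$. In the space form, the ball of volume $|B_t|$ has perimeter $|\partial B_t|\bigl(1-\frac{(n-1)K}{2(n+2)}t^2+O(t^4)\bigr)$. So the usual proof of the P\'olya--Szeg\H o inequality by the coarea formula gives
\begin{equation}\label{PS}
\int_M|Dv|^p\ge\int_{\R^n}(1+a|x|^2)|Dv^*|^p
\end{equation}
for all small $r$. Here $a\in\R$ is independent of $r$, and $a>0$ if $R(y)<0$.

\smallskip
\noindent$\bullet$ {\it Case} (iii).
Let $I:=\int|x|^{2-p}(v^*)^p$. By monotonicity $(v^*)^p\le CI|x|^{p-2-n}$. Hence $(v^*)^{s-p}\le CI^{\frac{s-p}p}|x|^{2-p}$, and $\|v\|_s^p\le CI$. By Hardy's inequality, $I\le C\int|x|^2|Dv^*|^p$. So \eqref{PS} yields
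$$
\int_M|Dv|^p\ge S^p\|v\|_q^p+c\|v\|_s^p.
$$
Since $s>p$, the term $\int|h|v^p\le C|B(y,r)|^{1-p/s}\|v\|_s^p$ is absorbed for small $r$.

\smallskip
\noindent$\bullet$ {\it Case} (i).
Let $\|v\|_q=1$, and fix $\sigma$ with $p<\sigma<\min\{2,\beta\}$. Define a compactly supported radial function $w$ by $w(\tau(t)):=v^*(t)$, where $\tau(t):=t(1-t^\sigma)$ for $0\le t\le2r$. For small $t$,
$$
\tau^{n-1}(\tau')^{1-p}=t^{n-1}\bigl(1-(p-1)(\beta-\sigma)t^\sigma+O(t^{2\sigma})\bigr)\le t^{n-1}(1+at^2),
$$
while $\tau^{n-1}\tau'\ge t^{n-1}(1-Ct^\sigma)$. Therefore \eqref{PS} gives
$$
\int_M|Dv|^p\ge\int_{\R^n}|Dw|^p\ge S^p\|w\|_{L^q(\R^n)}^p\ge S^p-C\int_{\R^n}|x|^\sigma(v^*)^q.
$$
By monotonicity $(v^*)^{q-p}\le C|x|^{-p}$, so the last integral is at most $Cr^{\sigma-p}\|v\|_p^p$. As $h(y)>0$, \eqref{local} follows for small $r$.
\end{proof}

\end{document}
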